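\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\om}{\omega}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ca}{\operatorname{Ca}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}

\title{Bounded Scalar Curvature and Calabi's Problem\\ on Non-Uniruled K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that K\"ahler metrics of bounded scalar curvature on a compact non-uniruled K\"ahler manifold subconverge outside a proper analytic subset, provided that their classes are bounded and their volumes stay away from zero. No stability condition, entropy bound or Sobolev inequality is assumed. As an application, every K\"ahler class on such a manifold contains a minimizing sequence for the Calabi energy that converges on a Zariski open set to a metric of constant scalar curvature.
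\end{abstract}

\section{Introduction and Main Results}

Let $(X,\om)$ be a compact connected K\"ahler manifold of dimension $n$. Calabi proposed to select a metric in the class $[\om]$ by minimizing
$$\Ca(\eta)=\int_X (S(\eta)-\bar S)^2\eta^n,\qquad \eta\in[\om],$$
where $S(\eta)$ is the scalar curvature and $\bar S$ its average. Darvas \cite{Da} introduced the metric $d_1$ on the space of K\"ahler potentials, and on Fano manifolds he related existence of K\"ahler--Einstein metrics to $d_1$--properness and to $d_1$--convergence of the K\"ahler--Ricci flow. This point of view led to a criterion for the existence of constant scalar curvature K\"ahler (cscK) metrics \cite{BDL,CC1,CC2}, and then to the uniform Yau--Tian--Donaldson correspondence \cite{BJ,DZ,Tr}. When the criterion fails, the approximate solutions leave every $d_1$--ball. The direction in which they escape is described by a geodesic ray \cite{Xi,Zh}, but the ray does not tell us whether the metrics themselves have a limit.

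This paper addresses that question in three steps. First, we show that a sequence with bounded scalar curvature either loses all of its volume, or subconverges outside an analytic set. Second, we show that total loss of volume is impossible unless $X$ is covered by rational curves. Third, we deduce that on all other manifolds Calabi's minimization problem produces a cscK metric on a Zariski open set, in every K\"ahler class, whether stable or not.

\subsection{Compactness Away from an Analytic Set}

For $L\geq 1$ let $\mathcal M(L)$ be the set of all K\"ahler metrics $\eta$ on $X$, in any class, such that
$$\int_X\eta\wedge\om^{n-1}\leq L,\qquad \int_X\eta^n\geq 1/L.$$
Let $Z\subsetneq X$ be an analytic subset, possibly empty, and let $T$ be a closed positive current. We say that $\eta_j$ \emph{converges to $T$ away from $Z$} if $\eta_j\to T$ weakly on $X$, $\eta_j\to T$ in $C^{1,\gamma}_{loc}(X\setminus Z)$ for all $\gamma<1$, and $T$ is positive definite on $X\setminus Z$.

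\begin{maintheorem}[Theorem \ref{compact}]\label{A}
Let $\eta_j\in\mathcal M(L)$ with $|S(\eta_j)|\leq\Lambda$. After passing to a subsequence, one of the following holds:
\begin{itemize}
\item[(a)] $\eta_j^n/\om^n\to0$ in measure with respect to $\om^n$;
\item[(b)] $\eta_j$ converges to a current $T$ away from a proper analytic subset $Z$.
\end{itemize}
Moreover, there is $m=m(X,\om,\Lambda)>0$ such that if $\eta_j\in[\om]$ and (b) holds, then either $\int_{X\setminus Z}T^n\leq\int_X\om^n-m$, or one can take $Z=\emptyset$.
\end{maintheorem}

For $n=1$, alternatives of this kind go back to Brezis--Merle \cite{BM} and Chen \cite{C1}. In higher dimensions, Chen--Cheng \cite{CC1,CC2} proved compactness on all of $X$ assuming in addition a bound on the entropy, which for metrics of bounded scalar curvature amounts to $d_1$--boundedness. The Riemannian compactness theorems \cite{TV,CW,ZZ} allow singular limits, but they assume a Sobolev inequality or a non-collapsing condition. Such hypotheses exclude the cusps that are expected in the unstable case.

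\subsection{Manifolds That Are Not Uniruled}

Alternative (a) does occur: pull back the Fubini--Study metric of $\mathbb{CP}^n$ by a diverging sequence of automorphisms. It turns out that rational curves are the only cause. Recall that $X$ is not uniruled if and only if $K_X$ is pseudoeffective (\cite{BDPP} for projective $X$, and \cite{Ou} in general). We only use the latter condition, which holds for instance when the Kodaira dimension is nonnegative. Let $\alpha>0$ be Tian's invariant of $[\om]$, the supremum of those $a$ for which $\int_Xe^{-av}\om^n$ is bounded over all $\om$--psh functions $v$ with $\sup_Xv=0$.

\begin{maintheorem}[Theorem \ref{noncollapse}]\label{B}
Suppose $K_X$ is pseudoeffective. Then every sequence $\eta_j\in\mathcal M(L)$ with $|S(\eta_j)|\leq\Lambda$ has a subsequence converging to a current $T$ away from a proper analytic subset $Z$. If $\eta_j\in[\om]$, then
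$$\int_{X\setminus Z}T^n\geq\Big(1+\frac{\Lambda}{n\alpha}\Big)^{-n}\int_X\om^n.$$
\end{maintheorem}

For cscK metrics the curvature hypothesis is automatic:

\begin{maincorollary}
If $K_X$ is pseudoeffective, then every sequence of cscK metrics in $\mathcal M(L)$ has a subsequence that converges smoothly to a cscK metric on a nonempty Zariski open set.
\end{maincorollary}

\begin{proof}
The scalar curvatures are cohomological constants, and these are bounded on $\mathcal M(L)$. Apply Theorem \ref{B} and elliptic bootstrapping.
\end{proof}

\subsection{Calabi's Problem in an Arbitrary K\"ahler Class}

Non-uniruled manifolds can have classes without cscK metrics, even when $K_X$ is ample \cite{Ro}. Donaldson conjectured that, along the Calabi flow or a minimizing sequence, an unstable manifold breaks into pieces that either carry extremal metrics or collapse \cite{Do1,Do2}. Sz\'ekelyhidi verified this on a ruled surface, using the circle symmetry \cite{Sz}. Our next theorem constructs the piece that is bimeromorphic to $X$, in all dimensions and without symmetry.

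\begin{maintheorem}[Section \ref{secmin}]\label{C}
Suppose $K_X$ is pseudoeffective, and let $[\om]$ be any K\"ahler class. There are K\"ahler metrics $\eta_j\in[\om]$ with uniformly bounded scalar curvature and $\Ca(\eta_j)\to\inf_{[\om]}\Ca$, converging to a current $T\in[\om]$ away from a proper analytic subset $Z$, such that:
\begin{itemize}
\item[(i)] On $X\setminus Z$ the current $T$ is a smooth K\"ahler metric of constant scalar curvature $c\in[\bar S,0]$, and $\max_XS(\eta_j)\to c$.
\item[(ii)] $\displaystyle\int_{X\setminus Z}T^n\geq\Big(1+\frac{|c|}{n\alpha}\Big)^{-n}\int_X\om^n$. If $[\om]$ contains no cscK metric, then $\int_{X\setminus Z}T^n<\int_X\om^n$.
\item[(iii)] The constant $c$ depends only on $[\om]$. It is the least number such that
\begin{equation}\label{charc}
\int_X(S(\eta)-c)_+^2\,\eta^n\leq\Ca(\eta)-\inf_{[\om]}\Ca\qquad\text{for all K\"ahler }\eta\in[\om].
\end{equation}
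\item[(iv)] $c=\bar S$ if and only if $\inf_{[\om]}\Ca=0$, and $c=0$ if and only if $c_1(X)=0$ in $H^2(X,\mathbb R)$.
\end{itemize}
\end{maintheorem}

For a polarized manifold, $\inf\Ca=0$ is equivalent to K-semistability \cite{Do3,Hi,LW}. Thus on a K-semistable non-uniruled manifold, the cscK equation $S=\bar S$ has a solution on a Zariski open set that is a limit of global approximate solutions. Parts (i) and (iv) also give a statement about smooth metrics on all of $X$:

\begin{maincorollary}
If $K_X$ is pseudoeffective and $c_1(X)\neq0$ in $H^2(X,\mathbb R)$, then every K\"ahler class on $X$ contains a metric of everywhere negative scalar curvature.
\end{maincorollary}

Finally, we consider the Calabi flow $\partial_tu_t=S(\om+\ddb u_t)-\bar S$.

\begin{maintheorem}[Section \ref{secflow}]\label{D}
Suppose $K_X$ is pseudoeffective, and let $\eta_t$, $t\geq0$, be a Calabi flow with uniformly bounded scalar curvature. Every sequence $t_j\to\infty$ has a subsequence along which $\eta_{t_j}$ converges, away from a proper analytic subset, to a cscK metric.
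\end{maintheorem}

\paragraph{Methods and earlier work.} Comparison with an auxiliary Monge--Amp\`ere equation is a technique of Chen--Cheng \cite{CC1}, developed further by Guo--Phong--Tong \cite{GPT}. In those works an entropy bound keeps the auxiliary potential under control. We make no attempt to bound it. Instead we use it as a barrier in the manner of Tsuji \cite{Ts}, and $Z$ is cut out by a multiplier ideal of its limit, as in Nadel's method \cite{Na,DK}. The main new estimates are Propositions \ref{twosided} and \ref{psef}. The computations in Propositions \ref{integral} and \ref{local} are adapted from \cite{CC1,CC2}. The minimizing sequence comes from the proximal equation of the K-energy, which was used by Hisamoto \cite{Hi} to compute $\inf\Ca$; for related recent work see \cite{LW,Zh,TZ}. We claim no novelty for that device, and we prove the version we need.

\paragraph{Open questions.} Our results establish only part of Donaldson's picture. We do not prove that $T$ is independent of the sequence, we do not determine its asymptotics along $Z$, and we do not describe the pieces carried by the volume that concentrates on $Z$. We also do not know whether the curvature bound in Theorem \ref{D} is automatic when $K_X$ is pseudoeffective. On projective space it can fail in finite time \cite{OA}.

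\section{Preliminaries}

\subsection{Potentials and Barriers}

We write $\Delta_\eta f=\tr_\eta\ddb f$, $\Ric\eta=-\ddb\log\det\eta$ and $S(\eta)=\tr_\eta\Ric\eta$. We put $\langle\nabla f,\nabla h\rangle_\eta=\operatorname{Re}\eta^{k\bar l}f_kh_{\bar l}$, so that $\int_X h\Delta_\eta f\,\eta^n=-\int_X\langle\nabla f,\nabla h\rangle_\eta\eta^n$.

Given $\eta\in\mathcal M(L)$, let $\theta$ be the $\om$--harmonic form in its class. In particular $\theta=\om$ if $\eta\in[\om]$. We set $\theta_v=\theta+\ddb v$ and define $u$, $F$, $V$ and $S$ by
$$\eta=\theta_u,\qquad\sup_Xu=0,\qquad\eta^n=e^F\om^n,\qquad V=\int_X\eta^n,\qquad S=S(\eta).$$
Then
\begin{equation}\label{Feq}
\Delta_\eta F=-S+\tr_\eta\Ric\om.
\end{equation}
Constants are always allowed to depend on $X$, $\om$ and $L$. The forms $\theta$ lie in a bounded subset of a finite dimensional space. Hence, by \cite{Ti}, there are $a_0,C>0$ such that
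\begin{equation}\label{skoda}
\int_X|v|\,\om^n+\int_Xe^{-2a_0v}\om^n\leq C\qquad\text{for all $\theta$--psh $v$ with }\sup_Xv=0.
\end{equation}

If $\beta_1,\beta_2$ are nef classes with $\beta_1^n>n\beta_1^{n-1}\cdot\beta_2$, then $\beta_1-\beta_2$ contains a K\"ahler current \cite{Po}. Apply this to $[\theta]$ and a small multiple of $[\om]$, and regularize by \cite{De2}. We obtain a uniform $\delta_0>0$ and, for each $\theta$, a function $\rho_0$ with
\begin{equation}\label{rho0}
\sup_X\rho_0=0,\qquad\theta_{\rho_0}\geq\delta_0\om,
\end{equation}
that is smooth outside an analytic set and tends to $-\infty$ along it. When $\theta=\om$ one can take $\rho_0=0$.

All our barriers come from the following consequence of Yau's theorem.

\begin{lemma}\label{barrier}
Let $E\subset X$ be closed, and let $g\geq0$ be a continuous function with $\int_Eg^n\eta^n<V$. Then there is a smooth $\psi$ with $\theta_\psi>0$, $\sup_X\psi=0$ and $\tr_\eta\theta_\psi>ng$ on $E$.
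\end{lemma}

\begin{proof}
Choose a smooth $\Gamma>0$ with $\Gamma>g^n$ on $E$ and $\int_X\Gamma\eta^n=V$, and solve $\theta_\psi^n=\Gamma\eta^n$ \cite{Ya}. The arithmetic--geometric mean inequality gives $\tr_\eta\theta_\psi\geq n\Gamma^{1/n}$.
\end{proof}

We also recall the a priori estimate of Chen--Cheng. For $\om_u^n=e^F\om^n$ put $\Ent(u)=\int_XF\om_u^n$.

\begin{theorem}[\cite{CC1,CC2}]\label{CC}
Let $\om_u$ be a smooth K\"ahler metric with $\sup_Xu=0$ and $\Delta_{\om_u}F=f+\tr_{\om_u}\beta$, where $f$ is a smooth function and $\beta$ ranges over a bounded set of smooth closed real $(1,1)$--forms. For every $q<\infty$, the norms $\|u\|_{W^{4,q}}$ and $\|F\|_{W^{2,q}}$ are bounded in terms of $q$, $\sup_X|f|$ and an upper bound for $\Ent(u)$.
\end{theorem}

\subsection{Weak Geodesics and the K-energy}\label{secgeod}

Here and in Section \ref{secmin} we rescale so that $\int_X\om^n=1$, and we normalize potentials by the Aubin--Mabuchi energy instead of the supremum:
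$$AM(u)=\frac1{n+1}\sum_{k=0}^n\int_Xu\,\om_u^k\wedge\om^{n-k}=0.$$
Let $\mathcal H_0$ be the space of smooth K\"ahler potentials with this normalization. If $u$ is a normalized K\"ahler potential of class $C^2$, let $[0,1]\ni t\mapsto u_t$ be the weak geodesic from $0$ to $u$ \cite{C2,Da}. It is convex in $t$, and we denote its terminal velocity by
$$\xi(u)=\dot u_1=\sup_{0\leq t<1}\frac{u-u_t}{1-t}.$$
The comparison principle gives $u_t\geq u-(1-t)\sup_Xu$, and therefore
\begin{equation}\label{xibound}
u\leq\xi(u)\leq\sup_Xu.
\end{equation}
From \cite[Theorems 1 and 3, Lemma 4.11, Corollary 4.14, Remark 6.3]{Da} we have
\begin{equation}\label{dp}
\int_X\xi(u)\om_u^n=0,\qquad\int_X|\xi(u)|^p\om_u^n=d_p(0,u)^p,
\end{equation}
\begin{equation}\label{d1}
0\leq\sup_Xu\leq C(1+d_1(0,u)),\quad d_1(0,u)\leq C(1+\sup_Xu),\quad\int_X|u|\om_u^n\leq Cd_1(0,u).
\end{equation}

\begin{lemma}\label{xicont}
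If normalized K\"ahler potentials $u_k$ converge in $C^2$ to a K\"ahler potential $u$, then $\xi(u_k)\to\xi(u)$ in $L^q(\om^n)$ for all $q<\infty$.
\end{lemma}

\begin{proof}
The geodesics converge uniformly by the comparison principle, so $\liminf_k\xi(u_k)\geq\xi(u)$ pointwise. These functions are uniformly bounded by \eqref{xibound}, so $\int_X(\xi(u)-\xi(u_k))_+\om_u^n\to0$. By \eqref{dp} also $\int_X(\xi(u)-\xi(u_k))\om_u^n\to0$. This gives convergence in $L^1$, and hence in $L^q$.
\end{proof}

For a closed real $(1,1)$--form $\chi$ let $\bar\chi=n\int_X\chi\wedge\om^{n-1}$. The K-energy $\mathcal K$ and the functional $\mathcal J_\chi$ vanish at $0$ and have variations
$$\delta\mathcal K=-\int_X(S(\om_u)-\bar S)\,\delta u\,\om_u^n,\qquad\delta\mathcal J_\chi=\int_X(\tr_{\om_u}\chi-\bar\chi)\,\delta u\,\om_u^n.$$
One has $\mathcal K=\Ent-\mathcal J_{\Ric\om}$, and $\mathcal J_\om=I-J$ in terms of Aubin's functionals. The standard estimates for these functionals, together with \eqref{d1}, give
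\begin{equation}\label{Jest}
\mathcal J_\om(u)\geq C^{-1}d_1(0,u)-C,\qquad|\mathcal J_{\Ric\om}(u)|\leq C(1+d_1(0,u)),\qquad u\in\mathcal H_0.
\end{equation}
If $t\mapsto v_t$ is the weak geodesic between $v_0,v_1\in\mathcal H_0$, then by \cite{C4,BB}
\begin{equation}\label{subslope}
\mathcal K(v_1)\geq\mathcal K(v_0)-\int_X(S(\om_{v_0})-\bar S)\,\dot v_0\,\om_{v_0}^n.
\end{equation}
For $\chi>0$ the functional $\mathcal J_\chi$ is convex along weak geodesics \cite{C3}, and satisfies the analogous inequality. Let $\Lambda_0=\sup_X|S(\om)-\bar S|$. Applying these facts to the geodesic between $0$ and $u\in\mathcal H_0$, in both directions, we get
\begin{equation}\label{Kest}
-\Lambda_0d_1(0,u)\leq\mathcal K(u)\leq-\int_X(S(\om_u)-\bar S)\xi(u)\om_u^n,
\end{equation}
\begin{equation}\label{Jconv}
\mathcal J_\chi(u)\leq\int_X(\tr_{\om_u}\chi-\bar\chi)\xi(u)\om_u^n.
\end{equation}

\section{Estimates for the Volume Form}

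Throughout this section $\eta\in\mathcal M(L)$ and $\sup_Xu=0$. We first show that if $u$ and $F$ are bounded on a set carrying a definite fraction of the volume, however small, then a single quasi-psh function controls $F$ on all of $X$.

\begin{proposition}\label{twosided}
Suppose $|S|\leq\Lambda$, and that for some $R>1$ the set $G=\{|F|<R,\ u>-R\}$ satisfies $\int_G\eta^n\geq V/R$. Then there is a function $\rho\leq0$, smooth outside an analytic set and tending to $-\infty$ along it, such that
\begin{equation}\label{Fbound}
\theta_\rho\geq\delta\om,\qquad\int_X|\rho|\om^n\leq C,\qquad|F|\leq C+B(u-\rho).
\end{equation}
Here $\delta,B,C>0$ depend only on $\Lambda$ and $R$. In particular $u-\rho\geq-C/B$.
\end{proposition}

\begin{proof}
Fix $g>1$ with $g^n(1-1/R)<1$, and $\sigma\in(0,1)$ with $(1-\sigma)g\geq1+\sigma$. Let $\psi$ be given by Lemma \ref{barrier} for $E=X\setminus G$ and the constant $g$. Put $\rho=(1-\sigma)\psi+\sigma\rho_0$. The first two inequalities in \eqref{Fbound} follow from \eqref{rho0} and \eqref{skoda}, with $\delta=\sigma\delta_0$.

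At the points of $E$ where $\rho$ is finite we have
$$\Delta_\eta(\rho-u)=\tr_\eta\theta_\rho-n\geq n\sigma+\delta\tr_\eta\om.$$
By \eqref{Feq}, $|\Delta_\eta F|\leq\Lambda+C\tr_\eta\om$. So for $B$ large, both functions $\pm F+B(\rho-u)$ have positive Laplacian at these points. Each of them therefore attains its maximum in $G$, where it is at most $R+BR$.
\end{proof}

If $K_X$ is pseudoeffective, we fix a quasi-psh function $\kappa\leq0$ with
$$-\Ric\om+\ddb\kappa\geq0.$$
The next estimate will provide the set $G$. It needs no curvature bound.

\begin{proposition}\label{psef}
Suppose $K_X$ is pseudoeffective, and let $a>0$. For $R\in\mathbb R$ put
$$I(R)=\int_{\{F+au\leq R\}}\Big(1-\frac S{na}\Big)_+^n\eta^n.$$
\begin{itemize}
\item[(i)] If $I(R)<V$, then there is a smooth $\psi$ with $\theta_\psi>0$, $\sup_X\psi=0$ and
$$F\geq R+\kappa+a(\psi-u)\quad\text{on }X.$$
\item[(ii)] There is $R_0$, depending only on $a$, such that $I(R_0)\geq V$.
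\end{itemize}
\end{proposition}

\begin{proof}
Let $\psi$ be given by Lemma \ref{barrier} for $E=\{F+au\leq R\}$ and $g=(1-S/na)_+$. The upper semicontinuous function $\Phi=\kappa-F+a(\psi-u)$ attains its maximum at some point $x$. Up to a constant, the smooth function $F-a(\psi-u)$ touches $\kappa$ from above at $x$. Hence
$$-\Ric\om+\ddb\big(F-a(\psi-u)\big)\geq0\quad\text{at }x.$$
Taking the trace with respect to $\eta$ and using \eqref{Feq}, we get $\tr_\eta\theta_\psi\leq n-S/a$ at $x$. Thus $x\notin E$. Since $\kappa,\psi\leq0$, it follows that $\Phi\leq\Phi(x)\leq-R$. This proves (i).

If $I(R)<V$, then $F\geq R+\kappa+a\psi$ by (i). Since $\int_Xe^F\om^n=V$, Jensen's inequality and \eqref{skoda} bound $R$ from above. This proves (ii).
\end{proof}

The last estimate of this section concerns the opposite situation, in which $u$ and $F$ are controlled on almost all of the volume. It is a variant of the $C^0$ estimate in \cite{CC1}. It will be important that the bound is linear in $s$, and that only an upper bound for $S$ is used.

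\begin{proposition}\label{smallmass}
Fix $A\geq1$ with $\Ric\om+(A-1)\om\geq0$. For every $\Lambda\geq0$ there are $m,C>0$ with the following property. If $\eta\in[\om]$, $S\leq\Lambda$, $s\geq0$ and $\int_{\{F-Au\geq s\}}\eta^n<m$, then
$$u\geq-s-C,\qquad\int_Xe^{2F}\om^n\leq Ce^{2s}.$$
\end{proposition}

\begin{proof}
Let $\eps=\min(a_0,1)$, $g=(\Lambda+An)/n\eps$ and $m=Vg^{-n}$. Lemma \ref{barrier} with $E=\{F-Au\geq s\}$ gives $\psi$ such that on $E$
$$\Delta_\eta(F-Au+\eps\psi)=-S-An+\tr_\eta\big(\Ric\om+(A-\eps)\om\big)+\eps\tr_\eta\om_\psi>0.$$
The maximum of $F-Au+\eps\psi$ is therefore attained outside $E$, so
$$F\leq s+Au-\eps\psi.$$
With \eqref{skoda} this gives the second estimate.

Next solve $\om_v^n=be^{-\eps\psi}\om^n$ with $\sup_Xv=0$, where $b$ is the normalizing constant. By \eqref{skoda} and Ko\l odziej's estimate for $L^2$ densities \cite{Ko}, we have $b\geq1/C$ and $v\geq-C$. At a minimum point $x$ of $u-v$ we have $e^F\geq be^{-\eps\psi}$, hence $s+Au(x)\geq\log b$. Consequently $u\geq v+u(x)-v(x)\geq-s-C$.
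\end{proof}

\section{Convergence Away from an Analytic Set}

We begin by inserting the barrier $\rho$ into the integral estimate of Chen--Cheng.

\begin{proposition}\label{integral}
In the situation of Proposition \ref{twosided}, for every $q\geq2$ there are $N,C>0$, depending only on $q$, $\Lambda$ and $R$, such that
$$\int_X(\tr_\om\eta+\tr_\eta\om)^qe^{N\rho}\om^n\leq C.$$
\end{proposition}

\begin{proof}
Put $p=nq$, $\varphi=u-\rho$ and
$$U=e^{-pF-b\varphi}\tr_\om\eta,\qquad H=(1-p)F-b\varphi,$$
where $b\geq pB$ will be chosen shortly. Note that $U\eta^n=e^H\tr_\om\eta\ \om^n$. Assume first that $\rho$ is smooth.

The Aubin--Yau inequality, together with $1/\tr_\om\eta\leq\tr_\eta\om$, gives
$$\Delta_\eta\log\tr_\om\eta\geq\frac{\Delta_\om F}{\tr_\om\eta}-C\tr_\eta\om.$$
We have $-\Delta_\eta\varphi\geq\delta\tr_\eta\om-n$. Using \eqref{Feq}, we can therefore fix $b$ so large that
\begin{equation}\label{logU}
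\Delta_\eta\log U\geq\frac{\Delta_\om F}{\tr_\om\eta}+\tr_\eta\om-C.
\end{equation}
Multiply by $U^p\eta^n$ and integrate:
\begin{equation}\label{intU}
p\int_XU^p|\nabla\log U|_\eta^2\eta^n+\int_XU^p(\tr_\eta\om-C)\eta^n\leq-\int_XU^{p-1}e^H\Delta_\om F\,\om^n.
\end{equation}
Since $\theta_\rho\geq0$, we have
$$-(p-1)\Delta_\om F=\Delta_\om H+b\Delta_\om\varphi\leq\Delta_\om H+b\tr_\om\eta.$$
We integrate by parts with respect to $\om$ and complete the square. The right side of \eqref{intU} is then at most
\begin{align*}
&-\frac1{p-1}\int_XU^{p-1}e^H\Big(|\nabla H|^2_\om+(p-1)\langle\nabla\log U,\nabla H\rangle_\om\Big)\om^n+\frac b{p-1}\int_XU^p\eta^n\\
&\qquad\leq\frac{p-1}4\int_XU^{p-1}e^H|\nabla\log U|_\om^2\,\om^n+\frac b{p-1}\int_XU^p\eta^n.
\end{align*}
As $|\nabla f|_\om^2\leq\tr_\om\eta\,|\nabla f|_\eta^2$, the gradient term is absorbed by the left side of \eqref{intU}. Thus
\begin{equation}\label{intU2}
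\int_XU^p(\tr_\eta\om-C_1)\eta^n\leq0
\end{equation}
for a uniform $C_1\geq1$.

If $\rho$ has poles, run the same computation with a regularized maximum $\rho_k$ of $\rho$ and $u-k$, which is smooth and $\theta$--psh. Only \eqref{logU} can fail, and only on $\{\varphi\geq k-1\}$, by at most $b\delta\tr_\eta\om$. On this set the corresponding function $U_k$ is $O(e^{-bk})$, for fixed $\eta$. Since $U_k\to U$ uniformly, \eqref{intU2} follows by letting $k\to\infty$.

Now $\tr_\om\eta\leq ne^F(\tr_\eta\om)^{n-1}$. On the set $\{\tr_\eta\om\leq2C_1\}$ this gives
$$U\leq Ce^{(1-p)F-b\varphi}\leq C,$$
by \eqref{Fbound}, $b\geq pB$ and $\varphi\geq-C$. Hence \eqref{intU2} implies $\int_XU^p\eta^n\leq C$. Finally, we use $\tr_\eta\om\leq ne^{-F}(\tr_\om\eta)^{n-1}$ and \eqref{Fbound} once more to get
$$\int_X(\tr_\om\eta+\tr_\eta\om)^qe^{-N\varphi}\om^n\leq C$$
for $N$ large. This finishes the proof, since $\varphi\leq-\rho$.
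\end{proof}

The passage from integral to pointwise bounds is local. Let $B_r\subset\mathbb C^n$ be the ball of radius $r$, let $g$ be a smooth K\"ahler metric on $B_4$ viewed as a matrix, and put
$$\lambda=\tr g+\tr g^{-1},\qquad p_n=4n(n+1).$$
In the next two results, $\nabla$ and $\Delta$ refer to $g$, while $L^q$ norms and $|df|$ are Euclidean.

\begin{lemma}\label{moser}
Let $r'<r\leq4$, and let $w\geq1$ be smooth on $B_r$. Suppose that $\|\lambda\|_{L^{p_n}(B_4)}\leq M$, $\|w\|_{L^1(B_r)}\leq M$ and
\begin{equation}\label{cacc}
\int\zeta^2w^{q-2}|\nabla w|^2dV_g\leq M\int(\zeta^2+|\nabla\zeta|^2)w^qdV_g
\end{equation}
for all $q\geq2$ and $\zeta\in C_c^\infty(B_r)$. Then $\sup_{B_{r'}}w\leq C(n,M,r,r')$.
\end{lemma}

\begin{proof}
Let $s=4n$, $\ell=2s/(s+1)$ and $f=\zeta w^{q/2}$. We have $\lambda^{-1}\leq g\leq\lambda$ and $\lambda^{-n}\leq\det g\leq\lambda^n$. H\"older's inequality and \eqref{cacc} give
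$$\|df\|_{L^\ell}^2\leq C\|\lambda^{n+1}\|_{L^s}\int|\nabla f|^2dV_g\leq Cq^2\|\lambda^{n+1}\|_{L^s}^2\|\zeta\|_{C^1}^2\|w^q\|_{L^{s/(s-1)}(\operatorname{supp}\zeta)}.$$
By the Sobolev inequality in real dimension $2n$,
$$\|\zeta^2w^q\|_{L^{4n/(4n-3)}}\leq Cq^2\|\zeta\|_{C^1}^2\|w^q\|_{L^{4n/(4n-1)}(\operatorname{supp}\zeta)}.$$
The exponent on the left is the larger one. Moser iteration, followed by the usual interpolation argument that lowers the initial exponent to $1$, proves the lemma.
\end{proof}

\begin{proposition}\label{local}
If $\|\lambda\|_{L^{p_n}(B_4)}\leq M$ and $|S(g)|\leq M$, then on $B_1$ we have $C^{-1}\leq g\leq C$ and $|d\log\det g|\leq C$, with $C=C(n,M)$.
\end{proposition}

\begin{proof}
Let $G=\log\det g$, so that $\Ric g=-\ddb G$ and $\Delta G=-S$. The function $w=e^G+e^{-G}\leq2\lambda^n$ satisfies $\Delta w\geq-Mw$, which implies an inequality of the form \eqref{cacc}. By Lemma \ref{moser}, $|G|\leq C$ on $B_3$. Testing $\Delta G=-S$ with $\zeta^2G$ then gives
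\begin{equation}\label{gradG}
\int_{B_2}|\nabla G|^2dV_g\leq C.
\end{equation}

Let $Q=e^{G/2}|\nabla G|^2$. We use covariant derivatives in a unitary frame. Bochner's formula and the identity $G_{k\bar l}=-R_{k\bar l}$ give
\begin{align*}
\Delta|\nabla G|^2&=|G_{kl}|^2+|\Ric g|^2+\Ric(\nabla G,\nabla G)-2\langle\nabla G,\nabla S\rangle,\\
\langle\nabla G,\nabla|\nabla G|^2\rangle&=\operatorname{Re}G_{kl}G_{\bar k}G_{\bar l}-\Ric(\nabla G,\nabla G).
\end{align*}
As observed in \cite{CC1}, the terms $\Ric(\nabla G,\nabla G)$ cancel in $\Delta Q$:
$$e^{-G/2}\Delta Q=\Big|G_{kl}+\frac12G_kG_l\Big|^2+|\Ric g|^2-\frac S2|\nabla G|^2-2\langle\nabla G,\nabla S\rangle.$$
The Aubin--Yau inequality with flat background gives $\Delta\log\tr g\geq-|\Ric g|$. On $B_3$ put $w=Q+\log\tr g+C_0$, with $C_0$ so large that $w\geq Q+1$. This is possible because $\tr g\geq ne^{G/n}$. Since $G$ is bounded,
$$\Delta w\geq-Cw-2e^{G/2}\langle\nabla G,\nabla S\rangle.$$
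Multiply by $\zeta^2w^{q-1}$ and integrate. In the last term, move the derivative off $S$, and use $|S|=|\Delta G|\leq M$ and $|\nabla G|^2\leq Cw$. We obtain
\begin{align*}
(q-1)\int\zeta^2w^{q-2}|\nabla w|^2dV_g\leq C\int\Big(&|\zeta||\nabla\zeta|w^{q-1}|\nabla w|+\zeta^2w^q\\
&+q\zeta^2w^{q-3/2}|\nabla w|+|\zeta||\nabla\zeta|w^{q-1/2}\Big)dV_g.
\end{align*}
Young's inequality turns this into \eqref{cacc}, with a new constant. By \eqref{gradG}, $w$ is bounded in $L^1(B_2)$. Hence $w\leq C$ on $B_1$ by Lemma \ref{moser}. Together with $|G|\leq C$, this proves the proposition.
\end{proof}

We can now prove Theorem \ref{A}.

\begin{theorem}\label{compact}
Let $\eta_j\in\mathcal M(L)$ with $|S(\eta_j)|\leq\Lambda$, and suppose that $\eta_j^n/\om^n$ does not tend to $0$ in measure. Then a subsequence converges to a current $T$ away from a proper analytic subset $Z$. If $\eta_j\in[\om]$ and $\int_{X\setminus Z}T^n>\int_X\om^n-m$, with $m$ from Proposition \ref{smallmass}, then one can take $Z=\emptyset$.
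\end{theorem}

\begin{proof}
Along a subsequence, the sets $\{e^{F_j}>\eps\}$ have $\om^n$--measure at least $\eps$, for some $\eps>0$. The sets $\{F_j\geq R\}$ and $\{u_j\leq-R\}$ have $\om^n$--measure at most $C/R$. Hence for large $R$, the set $\{|F_j|<R,\ u_j>-R\}$ has $\eta_j^n$--measure at least $\eps^2/2$. So Proposition \ref{twosided} applies with $R$ independent of $j$, and provides barriers $\rho_j$.

The $\rho_j$ are uniformly quasi-psh and bounded in $L^1$. Passing to a subsequence, we may assume that $\rho_j\to\rho_\infty$ in $L^1$ and $\eta_j\to T$ weakly. Let $N$ be given by Proposition \ref{integral} for $q=2p_n$, and define
$$Z=\{x\in X:\ e^{-2N\rho_\infty}\text{ is not integrable near }x\}.$$
This is a proper analytic subset, by the coherence of multiplier ideals \cite{Na}. Let $K\subset X\setminus Z$ be compact. The semicontinuity theorem of Demailly--Koll\'ar \cite[Main Theorem 0.2]{DK} gives $e^{-N\rho_j}\to e^{-N\rho_\infty}$ in $L^1(K)$. For large $j$ we therefore have
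$$\int_K(\tr_\om\eta_j+\tr_{\eta_j}\om)^{p_n}\om^n\leq C\Big(\int_Ke^{-N\rho_j}\om^n\Big)^{1/2}\leq C_K.$$
By Proposition \ref{local}, on compact subsets of $X\setminus Z$ the metrics $\eta_j$ are uniformly equivalent to $\om$, and the $F_j$ are uniformly Lipschitz. The $u_j$ are also locally bounded there, since they are bounded in $L^1$ and have locally bounded Laplacian.

The interior estimate for complex Monge--Amp\`ere equations with bounded Laplacian and positive H\"older right side \cite{Wa} now bounds $u_j$ in $C^{2,\gamma}_{loc}(X\setminus Z)$ for some $\gamma>0$. Then \eqref{Feq} bounds $F_j$ in $W^{2,q}_{loc}$ for all $q$. Differentiating $\eta_j^n=e^{F_j}\om^n$ twice bounds $u_j$ in $W^{4,q}_{loc}$. This proves the convergence away from $Z$.

For the last statement, choose a compact set $K\subset X\setminus Z$ with $\int_K\eta_j^n>\int_X\om^n-m$ for large $j$. On $K$ we have $F_j-Au_j<s$, for some $s\geq0$ independent of $j$. Proposition \ref{smallmass} bounds the entropy, and Theorem \ref{CC} gives uniform estimates on all of $X$.
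\end{proof}

We note a consequence of the $W^{4,q}_{loc}$ bounds. If $S(\eta_j)$ converges in measure to a constant $c$, then $S(T)=c$ almost everywhere on $X\setminus Z$. Schauder estimates, applied in turn to \eqref{Feq} and to the Monge--Amp\`ere equation, then show that $T$ is a smooth cscK metric there.

The next result contains Theorem \ref{B}.

\begin{theorem}\label{noncollapse}
Suppose $K_X$ is pseudoeffective, $\eta_j\in\mathcal M(L)$ and $|S(\eta_j)|\leq\Lambda$. Then $\eta_j^n/\om^n$ does not tend to $0$ in measure. If moreover $\eta_j\in[\om]$ converges to $T$ away from $Z$, then
$$\int_X\om^n\leq\Big(1+\frac\Lambda{n\alpha}\Big)^n\int_{X\setminus Z}T^n.$$
If in addition $S(\eta_j)$ converges in measure to a constant $c$, then
\begin{equation}\label{volc}
\int_X\om^n\leq\Big(1-\frac c{n\alpha}\Big)_+^n\int_{X\setminus Z}T^n.
\end{equation}
\end{theorem}

\begin{proof}
Take $a=a_0$ in general, and any $a\in(0,\alpha)$ when $\eta_j\in[\om]$. Then $e^{-au_j}$ is bounded in $L^{1+\eps}(\om^n)$ for some $\eps>0$. Let $E_j=\{F_j+au_j\leq R_0\}$, with $R_0$ from Proposition \ref{psef}(ii), and put
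$$h_j=\mathbf 1_{E_j}\Big(1-\frac{S(\eta_j)}{na}\Big)_+^ne^{F_j}.$$
Then $\int_Xh_j\om^n\geq\int_X\eta_j^n\geq1/L$. On the other hand $h_j\leq Ce^{-au_j}$, so the $h_j$ are uniformly integrable. Hence $e^{F_j}$ cannot tend to $0$ in measure.

If $\eta_j$ converges to $T$ away from $Z$, then $e^{F_j}\to T^n/\om^n$ almost everywhere. By uniform integrability, $\limsup_j\int_Xh_j\om^n$ is at most $(1+\Lambda/na)^n\int_{X\setminus Z}T^n$. When $S(\eta_j)\to c$ in measure, it is at most $(1-c/na)_+^n\int_{X\setminus Z}T^n$. Now let $a\to\alpha$.
\end{proof}

\section{Minimizing Sequences for the Calabi Energy}\label{secmin}

We use the normalizations of Section \ref{secgeod}. The statement of Theorem \ref{C} is not affected by rescaling $\om$. The Euler--Lagrange equation of the functional $\mathcal K(u)+d_2(0,u)^2/2\tau$ is
$$S(\om_u)-\bar S=\xi(u)/\tau.$$
We construct smooth approximate solutions. This step works on any compact K\"ahler manifold.

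\begin{proposition}\label{prox}
There is $C=C(X,\om)$ such that for every $\tau\geq1$ one can find $u\in\mathcal H_0$ with $|u|\leq C\tau$, $|S(\om_u)|\leq C$ and
$$\Big\|S(\om_u)-\bar S-\frac{\xi(u)}\tau\Big\|_{L^2(\om_u^n)}\leq\frac2\tau,\qquad S(\om_u)\leq\bar S+\frac{1+\sup_Xu}\tau,\qquad\mathcal K(u)\leq1-\frac{d_2(0,u)^2}\tau.$$
\end{proposition}

\begin{proof}
By \eqref{Jest}, we can fix $A'>0$ so large that $\chi=\Ric\om+A'\om$ is positive and
\begin{equation}\label{Jcoer}
\mathcal J_\chi(u)\geq(\Lambda_0+1)d_1(0,u)-C_0,\qquad u\in\mathcal H_0,
\end{equation}
for some $C_0>0$. Let $M\geq\Lambda_0+1$ be a constant to be chosen at the end, and let $h(u)$ be the function $\xi(u)/\tau$ truncated at the levels $\pm M$. Let $P_\eps$ be the heat operator of $\om$ at time $\eps>0$, and put
$$f(u)=P_\eps h(u)-\int_XP_\eps h(u)\,\om_u^n.$$
Then $|f(u)|\leq2M$, and each $C^k$ norm of $f(u)$ is bounded in terms of $M$ and $\eps$. For $s\in[0,1]$ consider the equation
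\begin{equation}\label{path}
S(\om_u)-\bar S=sf(u)+(1-s)(\tr_{\om_u}\chi-\bar\chi),\qquad u\in\mathcal H_0.
\end{equation}

\emph{Step 1: a priori estimates.} By \eqref{Kest} and \eqref{Jconv}, every solution satisfies
\begin{equation}\label{energy}
s\int_Xf(u)\xi(u)\om_u^n+(1-s)\mathcal J_\chi(u)\leq-\mathcal K(u)\leq\Lambda_0d_1(0,u).
\end{equation}
Put $C_1=(\Lambda_0+1)^2+C_0+1$. Let $\Sigma$ be the set of all solutions, for all $s$ and $\eps$, with $d_1(0,u)\leq2C_1\tau$. By \eqref{energy}, \eqref{dp} and \eqref{Jcoer}, $\mathcal K$ is bounded above on $\Sigma$, and by \eqref{Jest} so is the entropy. Theorem \ref{CC} shows that the closure of $\Sigma$ in $C^2$ is a compact set of K\"ahler potentials. By Lemma \ref{xicont}, the set $\{h(u):u\in\Sigma\}$ is relatively compact in $L^2(\om^n)$, so $P_\eps$ converges uniformly to the identity on it. We now fix $\eps$, depending on $\tau$ and $M$, so small that
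\begin{equation}\label{mollify}
(1+d_2(0,u))\,\|P_\eps h(u)-h(u)\|_{L^2(\om_u^n)}\leq1/\tau,\qquad u\in\Sigma.
\end{equation}
Pointwise we have $h(u)\xi(u)\geq(\Lambda_0+1)|\xi(u)|-(\Lambda_0+1)^2\tau$. So for $u\in\Sigma$, \eqref{dp} and \eqref{mollify} give
\begin{equation}\label{fxi}
\int_Xf(u)\xi(u)\om_u^n\geq\int_Xh(u)\xi(u)\om_u^n-1\geq(\Lambda_0+1)d_1(0,u)-(\Lambda_0+1)^2\tau-1.
\end{equation}
We insert this and \eqref{Jcoer} into \eqref{energy}. The conclusion is that, for our choice of $\eps$, every solution with $d_1(0,u)\leq2C_1\tau$ in fact satisfies
\begin{equation}\label{d1bound}
d_1(0,u)\leq C_1\tau.
\end{equation}
By elliptic bootstrapping, these solutions are also bounded in every $C^k$.

\emph{Step 2: existence for $s=1$.} Fix $\gamma\in(0,1)$ and let $\mathcal B=\{F\in C^{3,\gamma}(X):\int_XF\om^n=0\}$. For $F\in\mathcal B$, let $u=u[F]$ be the normalized potential whose volume form is proportional to $e^F\om^n$. By \cite{Ya}, the map $F\mapsto u[F]\in C^{5,\gamma}$ is continuous and bounded on bounded sets. Define $\Psi_s(F)\in\mathcal B$ by
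$$\Delta_{\om_u}\Psi_s(F)=\tr_{\om_u}\Ric\om-\bar S-sf(u)-(1-s)(\tr_{\om_u}\chi-\bar\chi).$$
The right side has $\om_u^n$--mean zero and lies in $C^{3,\gamma}$. By Schauder theory and Lemma \ref{xicont}, $\Psi:[0,1]\times\mathcal B\to\mathcal B$ is continuous and compact. Its fixed points are smooth, and by \eqref{Feq} they correspond to the solutions of \eqref{path}. By Step 1, for $D$ large there are no fixed points on the boundary of the bounded open set
$$\mathcal O=\{F\in\mathcal B:\ d_1(0,u[F])<2C_1\tau,\ \|F\|_{C^{3,\gamma}}<D\}.$$
For $s=0$ the right side above equals $A'\Delta_{\om_u}u$, so $\Psi_0(F)=A'u[F]+\text{const}$. If $F=t\Psi_0(F)$ with $t\in[0,1]$, then $\om_u^n$ is proportional to $e^{tA'u}\om^n$. The maximum principle (for $t>0$) then forces $u=0$, so $F=0$. Hence the Leray--Schauder degree of $\mathrm{id}-\Psi_0$ on $\mathcal O$ is $1$. The same holds for $\mathrm{id}-\Psi_1$, so there is $u\in\mathcal H_0$ satisfying \eqref{d1bound} and
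$$S(\om_u)-\bar S=f(u).$$

\emph{Step 3: removing the truncation.} In this step all constants are independent of $M$ and $\tau$. By \eqref{xibound} and \eqref{d1}, $P_\eps h(u)\leq\sup_Xu/\tau\leq C$. By \eqref{dp}, \eqref{mollify} and \eqref{d1bound}, the $\om_u^n$--mean of $P_\eps h(u)$ is at most $C_1+1$ in absolute value. Thus $S(\om_u)\leq C$.

By \eqref{energy} and \eqref{fxi},
\begin{equation}\label{Kupper}
\mathcal K(u)\leq1-\int_Xh(u)\xi(u)\om_u^n\leq1.
\end{equation}
So $\Ent(u)\leq C\tau$ by \eqref{Jest}. Write $\om_u^n=e^F\om^n$ and $\tilde u=u-\sup_Xu$. Using \eqref{d1} and $Fe^F\geq-1$, we get
$$\int_X(F-A\tilde u)_+\om_u^n\leq C\tau.$$
By Chebyshev's inequality, Proposition \ref{smallmass} applies to $\tilde u$ at a level bounded by $C\tau$. Therefore $|u|\leq C_2\tau$, with $C_2$ independent of $M$ and $\tau$.

We now choose $M=\max(C_2,\Lambda_0+1)$. By \eqref{xibound} the truncation is inactive, that is, $h(u)=\xi(u)/\tau$. By \eqref{dp} and \eqref{mollify}, the mean of $P_\eps h(u)$ is then at most $1/\tau$ in absolute value. The asserted estimates follow from the definition of $f(u)$, \eqref{mollify} and \eqref{Kupper}.
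\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\tau_j\to\infty$, let $u_j$ be given by Proposition \ref{prox}, and put
$$\eta_j=\om_{u_j},\qquad x_j=d_2(0,u_j)/\tau_j.$$
The numbers $x_j$ are bounded, and $\Ca(\eta_j)^{1/2}=x_j+o(1)$ by \eqref{dp}. By Theorems \ref{compact} and \ref{noncollapse}, we may assume that $\eta_j$ converges to $T$ away from a proper analytic subset $Z$. We may also assume that
$$\bar S+\sup_Xu_j/\tau_j\to c\geq\bar S.$$

\emph{The limit has constant scalar curvature.} By \eqref{xibound} and \eqref{skoda},
$$\int_X\big|\xi(u_j)-\sup_Xu_j\big|\,\om^n\leq\int_X\big|u_j-\sup_Xu_j\big|\,\om^n\leq C.$$
Hence $\bar S+\xi(u_j)/\tau_j\to c$ in $L^1(\om^n)$. On compact subsets of $X\setminus Z$ the measures $\eta_j^n$ and $\om^n$ are uniformly equivalent, so $S(\eta_j)\to c$ in measure. By the observation after Theorem \ref{compact}, $T$ is a smooth metric of constant scalar curvature $c$ on $X\setminus Z$. Since $S(\eta_j)\leq c+o(1)$ on $X$, we also have $\max_XS(\eta_j)\to c$.

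As $\int_{X\setminus Z}T^n\leq1$, estimate \eqref{volc} gives $c\leq0$ and the lower bound in (ii). If $\int_{X\setminus Z}T^n=1$, then by Theorem \ref{compact} we can take $Z=\emptyset$, and $T$ is a cscK metric on $X$. This proves (i) and (ii).

\emph{The sequence is minimizing.} Fix $v\in\mathcal H_0$. Let $\tau_j\zeta_j$ be the initial velocity of the weak geodesic from $v$ to $u_j$. By \cite[Theorem 1]{Da} and convexity in $t$,
$$\|\zeta_j\|_{L^2(\om_v^n)}=\frac{d_2(v,u_j)}{\tau_j}=x_j+o(1),\qquad\zeta_j\leq\frac{u_j-v}{\tau_j}\leq c-\bar S+o(1).$$
By \eqref{subslope} and Proposition \ref{prox},
$$\int_X(S(\om_v)-\bar S)\zeta_j\,\om_v^n\geq\frac{\mathcal K(v)-\mathcal K(u_j)}{\tau_j}\geq x_j^2-o(1).$$
Expanding the square, we obtain
$$\int_X(S(\om_v)-c)_+^2\om_v^n\leq\int_X(S(\om_v)-\bar S-\zeta_j)^2\om_v^n+o(1)\leq\Ca(\om_v)-x_j^2+o(1).$$
Since $v$ is arbitrary, this shows both that $\Ca(\eta_j)\to\inf\Ca$ and that \eqref{charc} holds. If $c'<c$, then
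$$\liminf_j\int_X(S(\eta_j)-c')_+^2\eta_j^n\geq(c-c')^2\int_{X\setminus Z}T^n>0.$$
So \eqref{charc} fails for $c'$, which proves (iii).

\emph{The extreme values of $c$.} If $\inf\Ca=0$, then $(c-\bar S)^2\int_{X\setminus Z}T^n=0$, so $c=\bar S$. Conversely, suppose $c=\bar S$. The functions $S(\eta_j)-\bar S$ are uniformly bounded, have mean zero, and have maximum tending to $0$. Hence $\Ca(\eta_j)\to0$.

If $c_1(X)=0$, then $\bar S=0$, and so $c=0$. Conversely, suppose $c=0$. Then $\int_{X\setminus Z}T^n=1$ by (ii), so $T$ is a cscK metric on $X$ and $\bar S=0$. The positive current $-\Ric\om+\ddb\kappa$ then has zero mass, so $c_1(X)=0$.
\end{proof}

\section{Applications to the Calabi Flow}\label{secflow}

Let $\mathcal Dh=\bar\partial\nabla^{1,0}h$, so that a metric is extremal exactly when $\mathcal DS=0$. On a non-uniruled manifold, limits of almost extremal metrics have constant scalar curvature:

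\begin{proposition}\label{PS}
Suppose $K_X$ is pseudoeffective, $\eta_j\in\mathcal M(L)$, and the functions $S_j=S(\eta_j)$ satisfy $|S_j|\leq\Lambda$ and $\int_X|\mathcal DS_j|^2_{\eta_j}\eta_j^n\to0$. Then a subsequence converges, away from a proper analytic subset, to a cscK metric.
\end{proposition}

\begin{proof}
By Theorem \ref{B}, we may assume that $\eta_j$ converges away from some $Z$. Fix $a\in(0,a_0]$. By \eqref{skoda}, the set $\{F_j+au_j\leq R\}$ has $\eta_j^n$--measure at most $Ce^R$. So Proposition \ref{psef}(i) applies with a very negative $R$ that does not depend on $j$. It gives functions $\psi_j$ such that the measures $\mu_j=e^{\kappa+a(\psi_j-u_j)}\om^n$ satisfy
$$\mu_j\leq C_a\eta_j^n,\qquad\mu_j(X)\leq C,\qquad\Ric\mu_j=\Ric\om-\ddb\kappa-a\,\ddb(\psi_j-u_j)\leq a\eta_j.$$
Here $C$ does not depend on $a$.

Let $\mu$ be a smooth volume form, and let $\Box=\bar\partial^*_\mu\bar\partial$ be the Laplacian defined by $\eta_j$ and $\mu$. The weighted Bochner formula (see \cite[Section 2.4]{Fu}) states that
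$$\|\Box h\|^2=\|\mathcal Dh\|^2+\int_X\Ric\mu\,(\nabla h,\nabla h)\,d\mu,$$
with all norms taken in $L^2(\mu)$. Also $\|\nabla h\|^2\leq\|h\|\,\|\Box h\|$. If $\Ric\mu\leq a\eta_j$, these combine to give $\|\nabla h\|^4\leq\|h\|^2(\|\mathcal Dh\|^2+a\|\nabla h\|^2)$, and hence
\begin{equation}\label{bochner}
\|\nabla h\|^2\leq a\|h\|^2+\|h\|\,\|\mathcal Dh\|.
\end{equation}
This inequality also holds for $\mu_j$. Indeed, by \cite[Th\'eor\`eme 9.1]{De1}, $\kappa$ is a decreasing limit of smooth functions $\kappa_l$ with $-\Ric\om+\ddb\kappa_l\geq-\lambda_l\om$, where the functions $\lambda_l$ are uniformly bounded and tend to $0$ almost everywhere. For fixed $j$ and $h$, the resulting error terms tend to $0$ by dominated convergence.

Taking $h=S_j$ in \eqref{bochner}, we get
$$\limsup_j\int_X|\nabla S_j|_{\eta_j}^2d\mu_j\leq Ca.$$
Enlarge $Z$ by the analytic set where $e^{-2\kappa}$ is not locally integrable. For a compact set $K\subset X\setminus Z$, the Cauchy--Schwarz inequality and \eqref{skoda} give
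$$\Big(\int_K|dS_j|_\om\,\om^n\Big)^2\leq C_K\int_X|\nabla S_j|^2_{\eta_j}d\mu_j\int_Ke^{-\kappa-a\psi_j}\om^n\leq C_K'a+o(1),$$
with $C_K'$ independent of $a$. As $a$ is arbitrary, $dS_j\to0$ in $L^1_{loc}(X\setminus Z)$. Since $X\setminus Z$ is connected, a subsequence of $S_j$ converges in measure to a constant. The observation after Theorem \ref{compact} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Along the flow, $\frac d{dt}\Ca(\eta_t)=-2\int_X|\mathcal DS(\eta_t)|^2\eta_t^n$. The last integral is therefore an integrable function of $t\in[0,\infty)$. So there are times $t_j'$ with $|t_j'-t_j|\to0$ along which it tends to $0$. Pass to a subsequence for which Proposition \ref{PS} applies to $\eta_{t_j'}$ and Theorem \ref{B} applies to $\eta_{t_j}$. Since $\partial_tu_t$ is bounded, $u_{t_j'}-u_{t_j}\to0$ uniformly. Hence the two limits agree as currents, and the theorem follows by taking the union of the two analytic sets.
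\end{proof}

\begin{thebibliography}{BDPP}
\bibitem[BB]{BB} R. Berman, B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, J. Amer. Math. Soc. 30 (2017).
\bibitem[BDL]{BDL} R. Berman, T. Darvas, C.H. Lu, Regularity of weak minimizers of the K-energy and applications to properness and K-stability, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).
\bibitem[BJ]{BJ} S. Boucksom, M. Jonsson, On the Yau--Tian--Donaldson conjecture for weighted cscK metrics, arXiv:2509.15016.
\bibitem[BM]{BM} H. Brezis, F. Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions, Comm. Partial Differential Equations 16 (1991).
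\bibitem[C1]{C1} X.X. Chen, Weak limits of Riemannian metrics in surfaces with integral curvature bound, Calc. Var. Partial Differential Equations 6 (1998).
\bibitem[C2]{C2} X.X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000).
\bibitem[C3]{C3} X.X. Chen, On the lower bound of the Mabuchi energy and its application, Int. Math. Res. Not. (2000).
\bibitem[C4]{C4} X.X. Chen, Space of K\"ahler metrics III. On the lower bound of the Calabi energy and geodesic distance, Invent. Math. 175 (2009).
\bibitem[CC1]{CC1} X.X. Chen, J. Cheng, On the constant scalar curvature K\"ahler metrics (I): A priori estimates, J. Amer. Math. Soc. 34 (2021).
\bibitem[CC2]{CC2} X.X. Chen, J. Cheng, On the constant scalar curvature K\"ahler metrics (II): Existence results, J. Amer. Math. Soc. 34 (2021).
\bibitem[CW]{CW} X.X. Chen, B. Weber, Moduli spaces of critical Riemannian metrics with $L^{n/2}$ norm curvature bounds, Adv. Math. 226 (2011).
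\bibitem[Da]{Da} T. Darvas, The Mabuchi geometry of finite energy classes, Adv. Math. 285 (2015).
\bibitem[DZ]{DZ} T. Darvas, K. Zhang, A YTD correspondence for constant scalar curvature metrics, arXiv:2509.15173.
\bibitem[De1]{De1} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).
\bibitem[De2]{De2} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).
\bibitem[DK]{DK} J.-P. Demailly, J. Koll\'ar, Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).
\bibitem[Do1]{Do1} S.K. Donaldson, Scalar curvature and stability of toric varieties, J. Differential Geom. 62 (2002).
\bibitem[Do2]{Do2} S.K. Donaldson, Conjectures in K\"ahler geometry, in Strings and Geometry, Clay Math. Proc. 3 (2004).
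\bibitem[Do3]{Do3} S.K. Donaldson, Lower bounds on the Calabi functional, J. Differential Geom. 70 (2005).
\bibitem[Fu]{Fu} A. Futaki, K\"ahler--Einstein Metrics and Integral Invariants, Lecture Notes in Math. 1314, Springer, 1988.
\bibitem[GPT]{GPT} B. Guo, D.H. Phong, F. Tong, On $L^\infty$ estimates for complex Monge--Amp\`ere equations, Ann. of Math. 198 (2023).
\bibitem[Hi]{Hi} T. Hisamoto, Lower bound of the Calabi functional and non-Archimedean K-energy, arXiv:2611.11938.
\bibitem[Ko]{Ko} S. Ko\l odziej, The complex Monge--Amp\`ere equation, Acta Math. 180 (1998).
\bibitem[LW]{LW} H. Li, B. Wang, Calabi-energy sublevels, K-stability and Calabi flow, arXiv:2611.14189.
\bibitem[Na]{Na} A. Nadel, Multiplier ideal sheaves and K\"ahler--Einstein metrics of positive scalar curvature, Ann. of Math. 132 (1990).
\bibitem[OA]{OA} OpenAI, A finite-time singularity of Calabi flow on projective space, preprint (2026), github.com/openai/math.
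\bibitem[Ou]{Ou} W. Ou, A characterization of uniruled compact K\"ahler manifolds, arXiv:2501.18088.
\bibitem[Po]{Po} D. Popovici, Sufficient bigness criterion for differences of two nef classes, Math. Ann. 364 (2016).
\bibitem[Ro]{Ro} J. Ross, Unstable products of smooth curves, Invent. Math. 165 (2006).
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, The Calabi functional on a ruled surface, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[Ti]{Ti} G. Tian, On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$, Invent. Math. 89 (1987).
\bibitem[TV]{TV} G. Tian, J. Viaclovsky, Moduli spaces of critical Riemannian metrics in dimension four, Adv. Math. 196 (2005).
\bibitem[TZ]{TZ} G. Tian, K. Zhang, On the geometry of K-semistable manifolds, arXiv:2612.01921.
\bibitem[Tr]{Tr} A. Trusiani, A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
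\bibitem[Ts]{Ts} H. Tsuji, Existence and degeneration of K\"ahler--Einstein metrics on minimal algebraic varieties of general type, Math. Ann. 281 (1988).
\bibitem[Wa]{Wa} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations, Math. Res. Lett. 19 (2012).
\bibitem[Xi]{Xi} M. Xia, On sharp lower bounds for Calabi-type functionals and destabilizing properties of gradient flows, Anal. PDE 14 (2021).
\bibitem[Ya]{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).
\bibitem[ZZ]{ZZ} J. Zhang, K. Zhou, On the geometry of non-collapsed polarized cscK surfaces, arXiv:2606.02816.
\bibitem[Zh]{Zh} K. Zhang, The optimal destabilizing ray of K-energy, arXiv:2612.02007.
\end{thebibliography}

\end{document}
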